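# Buy-at-Bulk Network Design with Any Number of Disjoint Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** In buy-at-bulk network design with protection, every demand must be routed on $k$ disjoint paths. Polylogarithmic approximations were known only for $k\le2$. The case $k\ge3$ was open even for uniform costs and edge-disjoint paths. We give an approximation ratio polynomial in $k$ and $\log n$ for every $k$, for arbitrary source–sink pairs, and for both edge- and vertex-disjoint paths. For nonuniform costs the ratio has one further factor, logarithmic in the range of the demands. The proof applies the duality method of Goel and Post to failures instead of cost functions.

## 1. Introduction

We are given an undirected graph $G$ in which each edge $e$ has a list of cable types $(c,\ell)$ with $c,\ell\ge0$. Carrying $z>0$ units on $e$ costs $\phi_e(z)=\min(c+\ell z)$, where the minimum is over the list, and $\phi_e(0)=0$. The instance is *uniform* if all $\phi_e$ are multiples of one function $\phi$.

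We are also given pairs $(s_i,t_i)$ with demands $d_i>0$ and requirements $k_i\le k$. For each pair we must choose $k_i$ disjoint $s_i$–$t_i$ paths and send $d_i$ units on each. "Disjoint" means either edge-disjoint or internally vertex-disjoint. The goal is to minimize the total cost.

Let $n$ bound the total number of vertices, edges, cable types and pairs. Let $D=\max d_i/\min d_i$. We may assume $k\le n$.

### Previous results

- **$k=1$.** Chekuri, Hajiaghayi, Kortsarz and Salavatipour [CHKS] gave the first polylogarithmic ratio for nonuniform costs. Gholami and Hajiaghayi [GH] recently obtained $O((\log n/\log\log n)^2)$.
- **$k=2$.** Antonakopoulos, Chekuri, Shepherd and Zhang [ACSZ] introduced protection and treated the single-cable model. Gupta, Krishnaswamy and Ravi [GuKR] gave $O(\log^2n)$ for uniform costs and edge-disjoint paths. Chekuri and Jain [CJ26] recently gave a polylogarithmic ratio for nonuniform costs.
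- **$k\ge3$.** Chekuri and Korula [CK] gave $2^{O(\sqrt{\log n})}$ for fixed $k$ and a single sink. Chekuri and Jain [CJ24, §1.3.2] call a polylogarithmic ratio for $k\ge3$ an important open problem, already for uniform costs.

### New results

**Theorem 1.** For both kinds of disjointness, there is a randomized polynomial-time algorithm with approximation ratio $O(k^4\log^{19}n\cdot\log(nD))$. For uniform costs there is one with ratio $O(k^4\log^{21}n)$, regardless of $D$. Here $k$ is part of the input.

The exponents are not optimized, and we claim no improvement for $k\le2$. The factor $\log D$ also appears in the $k=1$ rounding of [CJ24]. Under standard complexity assumptions, a factor $\log^{\Omega(1)}n$ is necessary even for $k=1$ [And], and a factor $k^{\Omega(1)}$ is necessary for vertex-disjoint paths [CCK].

Theorem 1 follows from a rounding theorem. Let $G$ have edge lengths $\ell\ge0$, and let $x\in[0,1]^E$. The *load* of a weighted family of paths on a vertex or edge is the total weight of the paths containing it. An *$x$-flow* $f$ is a family of at most $n$ simple $s$–$t$ paths, with weights $f_P$, whose load is at most $x_e$ on each edge $e$ and at most $1$ on each vertex other than $s,t$. Its *value* is $\sum_P f_P$, and its *length* is $\ell(f)=\sum_P f_P\ell(P)$.

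**Theorem 2.** Given $G,\ell,x,k$ and $D\ge1$, we can sample in polynomial time a subgraph $H$ with the following properties.

1. For every edge $e$, $\Pr[e\in H]\le\alpha x_e$, where $\alpha=O(k^4\log^{19}n\cdot\log(nD))$.
2. Fix any $h\in[1,D]$ and any $s$–$t$ $x$-flow $f$ of value at most $k$ and length at most $h$. With probability at least $1-n^{-3k}$, there is a subgraph $W\subseteq H$ such that:
   - its total length is at most $\beta h$, where $\beta=O(k^4\log^{15}n)$;
   - $W-F$ connects $s$ to $t$ for every set $F$ of at most $k$ vertices and edges that is avoided by at least one unit of $f$.

The sampler knows neither the fixed costs nor the pairs.

**Corollary 3.** Given edge costs, edge lengths and a bound $h>0$, each of the following problems has a randomized bicriteria approximation with cost factor $O(k^4\log^{20}n)$.

- (a) Buy $k_i$ disjoint paths of length at most $h$ for each pair. The length factor is $O(k^5\log^{15}n)$, and the time is polynomial.
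- (b) Buy a subgraph in which each pair $i$ stays within distance $h$ after any $k_i-1$ failures. The length factor is $O(k^4\log^{15}n)$, and the time is $n^{O(k)}$.

Problem (a) was left open in [CJ24]. For (b) with edge failures, the results of [CJ24], as improved by Filtser and Zuzic [FZ], cover either $k=2$ or a single source. In the single-source case their length factor is $\tilde O(k^k\log^2n)$.

### Method and credit

Goel and Post [GP] construct a distribution over trees that is good in expectation for many cost functions at once. By duality, it suffices to handle one weighted sum of the objectives, which they do with a level-by-level construction. The same duality underlies [CCGGP, Räc].

We use this method with objectives indexed by the vertices and edges that can fail. It yields a random hierarchy of clusters in which no vertex or edge lies on too much of the connecting structure. A set of $k$ failures touches only $O(k\log n)$ clusters. Inside untouched clusters we round as if there were no failures. Between touched clusters we use paths called *bridges*, few of which are destroyed.

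We also borrow the following tools:

- exponential ball carving [Bar];
- mixing two metrics and dropping a few nodes [HHZ, GHZ];
- tree rounding [GaKR] and its set-connectivity form [CGL];
- capping capacities to limit the damage from failures [CLLZ, CJ24].

## 2. Deriving the applications from Theorem 2

**Proof of Theorem 1.** Replace each edge $e=vw$ by two free edges $ve_v$ and $e_ww$ of length zero, together with one parallel edge $e_ve_w$ per cable type. For the edge-disjoint problem, also replace each original vertex by $k$ copies with the same neighbors, and use the first copy as the terminal.

The size grows polynomially. Since each $\phi_e$ is monotone and subadditive, solutions translate in both directions without increasing the cost. So we may assume that paths must be vertex-disjoint and that each edge has one type $(c_e,\ell_e)$.

Solve the linear program
$$\min\ \sum_e c_ex_e+\sum_i d_i\,\ell(f_i),\qquad f_i\text{ an $s_i$–$t_i$ $x$-flow of value }k_i .$$
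It has a compact arc formulation, and flow decomposition gives at most $n$ paths per pair. Let $Z$ be its value. If $Z=0$, the supports of the flows contain a solution of cost zero.

Otherwise put $h_i=\max\{\ell(f_i),Z/(nd_i)\}$. Then $\sum_i d_ih_i\le2Z$, and the $h_i$ lie within a factor $nD$ of each other. Rescale the lengths and apply Theorem 2 with $nD$ in place of $D$. With probability at least $1/2$, we have $c(H)\le4\alpha Z$ and every pair has its subgraph $W_i$.

Any set of fewer than $k_i$ edges and vertices other than $s_i,t_i$ is avoided by one unit of $f_i$. By Menger's theorem, $W_i$ contains $k_i$ disjoint paths. Route each pair by a minimum-length integral flow in $H$. The total cost is at most $(4\alpha+2\beta)Z$.

For uniform costs, we may assume $\phi(z)>0$ for $z>0$. Group the pairs by $j=\lfloor\log_2\phi(d_i)\rfloor$ and solve each group separately. In a group with largest demand $d$, first raise all demands to at least $d/n$, so that $D\le n$. This at most triples the cost, since $\phi(z+d)\le\phi(z)+\phi(d)\le3\phi(z)$ on each edge the group uses.

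Now take an edge with traffic $z$ in an optimal solution, of which $z_j$ comes from group $j$. Let $j^*$ be the highest group using it. Then $\phi(z)\ge2^{j^*}$ and $\phi(z_j)\le\min\{\phi(z),n2^{j+1}\}$. Hence $\sum_j\phi(z_j)=O(\log n)\,\phi(z)$, so the grouping loses a factor $O(\log n)$. ∎

**Proof of Corollary 3.** Minimize $\sum_e c_ex_e$ under the following constraints.

- For (a), after the reduction above, require for each pair an $x$-flow of value $k_i$ and length at most $kh$.
- For (b), require for each pair and failure set an $x$-flow of value $1$ and length at most $h$ that avoids the set.

Rescale the length bound to $1$, apply Theorem 2 with $D=1$, and take a union bound over the flows. For (a), finish with Menger's theorem. ∎

The rest of the paper proves Theorem 2.

## 3. Hierarchies

Write $\Lambda=\log_2n$. Subdivide every edge of $G$ to obtain a graph $\Gamma$ with at most $n$ *nodes*.

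- A *vertex node* $v$ has $x(v)=1$ and $\ell(v)=0$.
- An *edge node* has the value and length of its edge. Its degree is at most two.

Remove all edge nodes with $x<1/(8n)$. The length of a path or node set is the sum of its node lengths. We identify a node set with the subgraph it induces.

For a sufficiently small constant $c_0>0$, put
$$\varepsilon=\frac{c_0}{k^2\Lambda^6},\qquad u(v)=\min\{x(v),\varepsilon\}.$$
Thus $\varepsilon/(8n)\le u(v)\le\varepsilon$. Also put
$$L=\lceil\log_2(8n^2)\rceil,\qquad \kappa=2\ln(2n),\qquad \lambda=48\kappa(L+1)=O(\Lambda^2).$$

The first lemma is the Goel–Post reduction. They use the ellipsoid method. Our objectives are polynomially bounded, so multiplicative weights suffice.

**Lemma 4.** Let $X_1,\dots,X_m$ be functions with values in $[0,M]$, where $m\ge2$. Suppose that a randomized oracle, given any probability vector $p$, returns $o$ with $\mathbb E\sum_jp_jX_j(o)\le1$. Then with $T=\lceil M\ln m\rceil$ oracle calls we can sample $o$ such that $\mathbb EX_j(o)\le3$ for every $j$.

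*Proof.* In call $\tau$, use $p^\tau_j\propto\prod_{i<\tau}(1+X_j(o_i)/M)$, and let $o_\tau$ be the answer. Since $2^a\le1+a\le e^a$ on $[0,1]$, for every $j$ we have
$$2^{\sum_\tau X_j(o_\tau)/M}\le m\exp\Big(\sum_\tau\langle p^\tau,X(o_\tau)\rangle/M\Big).$$
Taking logarithms and expectations gives $\mathbb E\sum_\tau X_j(o_\tau)\le2T/\ln2<3T$. Output a uniformly random $o_\tau$. ∎

**Lemma 5 (carving).** Given node weights $a\ge0$ on a graph with at most $n$ nodes, we can randomly delete nodes and partition the rest into pairwise nonadjacent clusters such that:

- each node $v$ is deleted with probability at most $\kappa a(v)$;
- each cluster has a rooted spanning tree whose root paths have $a$-weight at most $1$.

*Proof.* Pick a remaining node $z$. Let $d(v)$ be the least weight of a $z$–$v$ path in the remaining graph, counting both ends. Draw $\theta$ from the exponential distribution with rate $\kappa/2$. Form the cluster $\{v:d(v)\le\theta\}$, if it is nonempty, with its shortest-path tree. Delete the nodes with $d(v)-a(v)\le\theta<d(v)$. These include all remaining neighbors of the cluster. Repeat on the rest of the graph.

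Each iteration removes $z$, so there are at most $n$ iterations. By memorylessness, given that $v$ is removed in an iteration, it is deleted with probability at most $\kappa a(v)/2$.

Draw $n$ radii in advance and condition on all being at most $1$. This event has probability at least $1-ne^{-\kappa/2}=1/2$, so the deletion probabilities at most double. ∎

A **hierarchy of scale $\Delta$** consists of the following.

- A rooted forest of node sets, called *clusters*, with levels in $\{0,\dots,L\}$. Roots have level $L$. A child is a subset of its parent and lies one level lower. Clusters on the same level are disjoint and nonadjacent.
- For each cluster $C$, a spanning tree $T_C$ of $C$, rooted at a *center* $z_C$, whose root paths have length at most $\lambda\Delta$.
- A set of *dropped* nodes, which includes all nodes lying in no cluster.

Clusters on different levels count as distinct even if they are equal as sets.

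The *home* of an undropped node is the lowest cluster containing it. Let $S_C$ be the set of undropped nodes with home $C$. Let $\partial C$ be the set of undropped nodes outside $C$ that are adjacent to $C$. A path is *intact* if it has no dropped node. An intact path lies in a single level-$L$ cluster.

We will use this fact:
$$\text{the home of every }b\in\partial C\text{ is a proper ancestor of }C.\tag{1}$$
Indeed, by nonadjacency $b$ lies in no cluster on the level of $C$, so its home is on a higher level. The ancestor of $C$ on that level contains a neighbor of $b$, and therefore equals the home.

Let $Y$ be either the set of all nodes or the set of edge nodes. A hierarchy is *$Y$-admissible* if every node outside $Y$ is undropped and has a home of level $0$.

**Lemma 6.** Suppose a polynomial-time rule assigns to each $Y$-admissible hierarchy a weighted family of root paths of the trees $T_C$. Let $m_C$ be the total weight in $T_C$, and suppose that always
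$$\sum_C2^{\operatorname{lev}C}m_C\le A\sum_C2^{\operatorname{lev}C}u(S_C).\tag{2}$$
Then in polynomial time we can sample a $Y$-admissible hierarchy of scale $\Delta$ such that:

- (a) each fixed simple path of length at most $\Delta$ is intact with probability at least $1/2$;
- (b) the expected load of the family on each $v\in Y$ is $O(A\Lambda^2)\,u(v)$.

The same holds in every induced subgraph of $\Gamma$.

*Proof.* Put $\rho=1+4\kappa L$. We apply Lemma 4 to the objectives
$$X_v=\frac{\operatorname{load}(v)}{2A\rho\,u(v)}\quad(v\in Y),\qquad X'_v=\frac{12\cdot\mathbf 1[v\text{ dropped}]}{\ell(v)/\Delta+1/n}\quad(v\in\Gamma).$$
By (2), every load is at most $A2^L\varepsilon n$, so all objectives are $O(n^4)$. The conclusion of Lemma 4 gives (b). It also gives $\Pr[v\text{ dropped}]\le(\ell(v)/\Delta+1/n)/4$, and (a) follows by a union bound. It remains to build the oracle.

Let $p_v$ be the given coefficient of $X_v$. Put $w(v)=p_v/u(v)$ on $Y$ and $w(v)=0$ elsewhere. Put $r_j=2^j/(\varepsilon n)$. Then $\sum_v w(v)u(v)\le1$ and $\sum_v w(v)\le8n/\varepsilon\le r_L$.

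To obtain level $L$, carve $\Gamma$ with weights $\ell(v)/(\lambda\Delta)$ and drop the deleted nodes. For $j=L-1,\dots,0$, obtain level $j$ by carving each level-$(j+1)$ cluster with weights
$$a_j(v)=\frac{w(v)}{r_j}+\frac{\ell(v)}{\lambda\Delta}.$$
A deleted node is dropped if its second term exceeds its first. Otherwise its home is the cluster being carved.

Nodes outside $Y$ have weight zero and are never deleted, so the hierarchy is $Y$-admissible. Root paths on level $j$ have length at most $\lambda\Delta$ and $w$-weight at most $r_j$.

A node $v$ is dropped with probability at most $2\kappa(L+1)\ell(v)/(\lambda\Delta)=\ell(v)/(24\Delta)$. Hence $\mathbb EX'_v\le1/2$.

A node $v$ gets a home on level $j+1$ with probability at most $2\kappa w(v)/r_j$. Therefore
$$\mathbb E\sum_Cr_{\operatorname{lev}C}\,u(S_C)\le r_0\varepsilon n+4\kappa L\sum_v w(v)u(v)\le\rho.$$
Also $\sum_v w(v)\operatorname{load}(v)\le\sum_C r_{\operatorname{lev}C}\,m_C$. With (2), this gives $\mathbb E\sum_v p_vX_v\le1/2$. The two kinds of objectives together contribute at most $1$, as required. ∎

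## 4. Rounding without failures

A *$\Delta$-family* is a multiset $\mathcal P$ of oriented simple paths in which each path $P$ has length at most $\Delta$ and weight $f_P\ge1/(16n)$, and whose load is at most $u$ on every node. Single-node paths are allowed. We write $f(\mathcal A)$ for the total weight of a subfamily $\mathcal A$.

**Lemma 7.** Given a node set $Q$ and a scale $\Delta$, we can sample $B\subseteq Q$ in polynomial time with $\Pr[e\in B]=O(\Lambda^4)\,u(e)$ for every edge node $e$. Moreover, for every $\Delta$-family $\mathcal P$ in $Q$, there are random sets $\mathcal S\subseteq\mathcal P$ and $U\subseteq B$, coupled with $B$, such that:

- (a) $\mathbb E|\mathcal S|=O(\Lambda)f(\mathcal P)$ and $\ell(U)=O(\Lambda^3)\Delta|\mathcal S|$;
- (b) for each fixed $\mathcal A\subseteq\mathcal P$, with probability $\Omega(\min\{1,f(\mathcal A)\}/\Lambda^2)$ there are $P,P'\in\mathcal A\cap\mathcal S$ such that $U$ contains a path from the first node of $P$ to the last node of $P'$.

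*Proof.* **The forest.** Let $Y$ be the set of edge nodes. Given a $Y$-admissible hierarchy of $Q$, attach each undropped node as a leaf below its home. Each non-root member $X$ of the resulting forest gets a *link*, which is a root path in its parent's tree.

- For a leaf $v$, the link leads to $v$ and has weight $y(v)=u(v)$.
- For a cluster $C$, the link leads to $z_C$ and has weight $y(C)=u(\partial C)$.

By (1) and admissibility, $\partial C$ consists of edge nodes. An edge node with a home on level $j$ lies in $\partial C$ for at most two clusters on each level $i<j$, and for no others. Since $\sum_{i<j}2\cdot2^{i+1}\le4\cdot2^j$, the links satisfy (2) with $A=5$. Sample the hierarchy by Lemma 6.

**The sample.** For each cluster $C$ and each power of two $q\in[1/(16n),1]$, activate $(C,q)$ independently with probability $q$. For an active pair, define on the subtree of $C$
$$\hat y(C)=1,\qquad\hat y(X)=\min\{\hat y(\operatorname{parent}X),\,y(X)/q\}.$$
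Run the following experiment twice, independently. Mark $C$. Mark each child $X$ of a marked member independently with probability $\hat y(X)/\hat y(\operatorname{parent}X)$. Add the links of all marked proper descendants of $C$ to $B$.

In one experiment, $X$ is marked with probability $\hat y(X)$. Summing over the $O(\Lambda^2)$ pairs $(C,q)$ with $C$ above $X$, the link of $X$ is added with probability $O(\Lambda^2)y(X)$. Lemma 6(b) now gives the bound on $\Pr[e\in B]$.

**The selection.** The *apex* of an intact path is the lowest cluster containing both its ends. For every proper descendant $X$ of $C$,
$$f(\{P\text{ intact with apex }C\text{ and first node in the subtree of }X\})\le y(X).\tag{3}$$
This holds because each such path contains $X$ if $X$ is a leaf, and meets $\partial X$ otherwise. The same bound holds for last nodes.

In the first experiment for $(C,q)$, consider each intact $P$ that has apex $C$, weight $f_P\le q$, and a marked first node $v$. Select $P$ independently with probability $f_P/(q\hat y(v))$, which is at most $1$ by (3). If it is selected, put $P$ in $\mathcal S$ and add to $U$ the links from $v$ up to $C$. In the second experiment, do the same with last nodes.

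Given activation, an experiment selects an intact path with apex $C$ and weight $f_P\le q$ with probability exactly $f_P/q$. Each member of $\mathcal S$ accounts for at most $2(L+1)$ links. This proves (a).

**Proof of (b).** All weights are at most $\varepsilon\le1/2$. So if $f(\mathcal A)>1$, we may pass to a subfamily of weight in $[1/2,1]$.

Fix the hierarchy. Let $\mathcal A_C$ be the intact members of $\mathcal A$ with apex $C$, and let $\omega_C=f(\mathcal A_C)$. If $\omega_C>0$, take the power of two $q\in[\omega_C,2\omega_C)$ and condition on $(C,q)$ being active. Let $Z$ count the members of $\mathcal A_C$ selected in the first experiment. Then $\mathbb EZ=\omega_C/q\ge1/2$.

Suppose the first nodes of two distinct members $P,P'$ have lowest common ancestor $X$. Then both are selected with probability $f_Pf_{P'}/(q^2\hat y(X))$. By (3) and $\omega_C\le q$, the members of $\mathcal A_C$ that start in the subtree of $X$ weigh at most $q\hat y(X)$. For each $P$ there are at most $L+2$ choices of $X$. Hence $\mathbb EZ^2\le(L+3)\,\mathbb EZ$, and
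$$\Pr[Z>0]\ge\frac{(\mathbb EZ)^2}{\mathbb EZ^2}\ge\frac1{2(L+3)}.$$

The same holds, independently, in the second experiment. If both succeed, $U$ contains the required connection through $z_C$. Thus $C$ succeeds with probability at least $\omega_C/(4(L+3)^2)$.

These events are independent over $C$, so one of them occurs with probability $\Omega(\sum_C\omega_C/\Lambda^2)$. Finally, $\mathbb E\sum_C\omega_C\ge f(\mathcal A)/2$ by Lemma 6(a). ∎

## 5. The rounding algorithm

Given a hierarchy of $\Gamma$, define the following objects.

**Spokes.** The *spoke* of an undropped node $b$ is the root path to $b$ in the tree of its home. It has weight $u(b)$.

**Ramps and bridges.** Let $b\in\partial C$ have home $C'$. The *ramp* $(C,b)$ is a root path in $T_C$ to a neighbor of $b$. It has weight
$$y(C,b)=u(b)\min\Big\{1,\frac{u(S_C)}{u(\partial C\cap S_{C'})}\Big\}.$$
The *bridge* $(C,b)$ is the union of this ramp and the spoke of $b$. It connects $z_C$ to $z_{C'}$ and has length at most $2\lambda\Delta$. Note that
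$$\sum_{b\in\partial C\cap S_{C'}}y(C,b)=\mu(C,C'):=\min\{u(S_C),\,u(\partial C\cap S_{C'})\}.\tag{4}$$

By (1) and (4), the spokes and ramps in $T_C$ weigh at most $(L+1)u(S_C)$. Apply Lemma 6 to this rule, with $Y$ the set of all nodes and $A=L+1$. From now on, "hierarchy" means one sampled in this way. It satisfies
$$\mathbb E[\text{load of spokes and ramps on }v]=O(\Lambda^3)\,u(v)\quad\text{for every node }v.\tag{5}$$

**Regions.** Each cluster $C$ has a *region* $C^+$, consisting of $C$ and all edge nodes adjacent to it. Each node $v$ also has a region $\{v\}$. Regions are indexed by their cluster or node. A node lies in at most two regions $C^+$ per level.

**The algorithm.** Let $R=\lceil c_1k\Lambda^3/\varepsilon\rceil=O(k^3\Lambda^9)$, where $c_1$ is a large constant. Buy all nodes with $x\ge\varepsilon$, which includes all vertex nodes. Then run $\lceil5k\Lambda\rceil$ independent *phases*. Each phase does the following.

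1. For each power of two $\Delta\in[n^{-2},16D]$, sample $J=\lceil\log_2(200kn)\rceil$ independent hierarchies of scale $\Delta$.
2. In each hierarchy, buy the spokes of all undropped vertex nodes.
3. Run $R$ independent *steps*. In each step, independently for each hierarchy:
   - for each region, sample $B$ independently by Lemma 7, and buy $B$ and the spokes of its undropped nodes;
   - choose each bridge $(C,b)$ independently with probability $y(C,b)$, and buy it.

Let $H$ consist of everything bought. The running time is polynomial in the input size.

**Proof of Theorem 2(1).** Condition on one hierarchy. An edge node $b$ lies in $O(\Lambda)$ regions and in $O(\Lambda)$ sets $\partial C$. So over the $R$ steps, the probability that $b$ enters some $B$, or that some bridge $(C,b)$ is chosen, is $O(R\Lambda^5)u(b)$.

It follows that every spoke and every ramp is bought with probability at most $O(R\Lambda^5)$ times its weight. For spokes of vertex nodes, this holds because $R\varepsilon\ge1$.

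By (5), one hierarchy buys a given edge node $e$ with probability $O(R\Lambda^8)u(e)$. There are $O(k\Lambda^2\log(nD))$ hierarchies in all. The initial purchase adds at most $x_e/\varepsilon$. The total is $O(k^4\Lambda^{19}\log(nD))\,x_e$. ∎

## 6. A short witness

Fix $f$ and $h$ as in Theorem 2(2), and consider one phase. We construct a short random set $W$ of bought nodes. **The construction does not depend on the failure set.** It is used only in the analysis.

**Segments.** Discard the paths of $f$ that have weight below $1/(8n)$ or length above $8h$. This removes weight at most $1/4$, and the remaining paths lie in $\Gamma$.

Call a node *heavy* if it is $s$ or $t$, or if its remaining load is at least $\varepsilon$. Heavy nodes are bought, and their total length is at most $h/\varepsilon$.

A *segment* $\sigma$ is a maximal nonempty run of non-heavy nodes on a remaining path. It inherits the weight of that path, written $f_\sigma$. Its two neighbors on the path are heavy, and we call them its *anchors*. The segments have load at most $u$ and total weight at most $kn$.

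Let $\Delta_\sigma$ be the least power of two that is at least $\max\{\ell(\sigma),h/(kn)\}$. Then
$$\sum_\sigma f_\sigma\Delta_\sigma\le4h.\tag{6}$$
These scales lie in $[h/(kn),16h]$. From now on we consider only the $O(\Lambda^2)$ hierarchies of the phase with scales in this range.

*Assign* $\sigma$ to the first hierarchy of scale $\Delta_\sigma$ in which it is intact, if there is one. Homes and spokes of its nodes refer to that hierarchy.

**Chains.** Take both orientations of every assigned segment, each with weight $f_\sigma/2$. The oriented segments still have load at most $u$.

For an oriented segment $\sigma$, let $b_1$ be its first node and $C_1$ the home of $b_1$. While $\sigma\not\subseteq C_i$, let $b_{i+1}$ be the first node of $\sigma$ outside $C_i$, and let $C_{i+1}$ be its home. Then $b_{i+1}\in\partial C_i$, so by (1), $C_{i+1}$ is a proper ancestor of $C_i$.

This gives a *chain* $C_1,\dots,C_m$ with $m\le L+1$. The cluster $C_m$ contains $\sigma$ and is the home of one of its nodes. It is therefore the lowest cluster containing $\sigma$, and is the same for both orientations.

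**Pieces.** The oriented segment gives the following *pieces*, each of weight $f_\sigma/2$.

| Piece | Path | Region | Exit |
|---|---|---|---|
| $P_0$ | the single node $b_1$ | $\{b_1\}$ | $b_1$ |
| $P_i$, $1\le i<m$ | the prefix of $\sigma$ before $b_{i+1}$, extended by $b_{i+1}$ if that is an edge node | $C_i^+$ | $b_{i+1}$ |
| $P_m$ | all of $\sigma$ | $C_m^+$ | none |

An oriented segment gives at most one piece to each region. So the pieces of a region form a $\Delta$-family, where $\Delta$ is the scale of the hierarchy.

**Bridge weights.** Let $g(C,C')$ be the total weight of the oriented segments whose chain goes directly from $C$ to $C'$. Each of them meets both $S_C$ and $\partial C\cap S_{C'}$. Hence $g(C,C')\le\mu(C,C')$. For $b\in\partial C\cap S_{C'}$, put
$$y'(C,b)=y(C,b)\,\frac{g(C,C')}{\mu(C,C')}\le y(C,b),$$
with $0/0=0$. By (4), these numbers sum to $g(C,C')$.

**The witness.** Start with $W$ equal to the set of heavy nodes. In each step, add the following.

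- For each region, add the set $U$ that Lemma 7 gives for the pieces of that region.
- For each piece in $\mathcal S$ that has an exit and whose last node is in $B$, add the spoke of its exit.
- Add each chosen bridge $(C,b)$ independently with probability $y'(C,b)/y(C,b)$.

Everything added is bought, since an exit is either a vertex node or the last node of its piece. Given the hierarchies, the additions in different steps are independent.

By Lemma 7(a) and (6), the pieces and their spokes add expected length $O(\Lambda^4)(L+2)\cdot4h$ per step. The bridges add at most $2\lambda L\cdot4h$. Therefore, at the end of the phase,
$$\mathbb E\,\ell(W)=O(R\Lambda^5)\,h.\tag{7}$$

## 7. The witness survives failures

Fix a set $F$ of at most $k$ nodes that is avoided by one unit of the original flow $f$. Then $s,t\notin F$, and the remaining paths that avoid $F$ weigh at least $3/4$.

**Lemma 8.** At the end of the phase, $W\setminus F$ connects $s$ to $t$ with probability at least $4/5$.

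We prove this in Sections 7.1–7.3.

### 7.1 The damage is small

Call a cluster $C$ *touched* if $C^+$ meets $F$. Ancestors of touched clusters are touched. Each hierarchy has at most $\nu=2k(L+1)$ touched clusters.

Let $\Phi$ be the total weight of the spokes and ramps that meet $F$, over our $O(\Lambda^2)$ hierarchies. By (5), $\mathbb E\Phi=O(k\Lambda^5\varepsilon)$. By Lemma 6(a), the unassigned segments have expected weight at most $kn2^{-J}\le1/200$.

So if $c_0$ is small enough, Markov's inequality shows that with probability at least $9/10$,
$$(\nu+1)\Phi\le\tfrac18\quad\text{and the unassigned segments weigh at most }\tfrac18.\tag{8}$$
Fix hierarchies satisfying (8).

Call a segment *lost* if it is unassigned or contains a node whose spoke meets $F$. The segments through a node $b$ weigh at most $u(b)$, which is the weight of its spoke. So the lost segments weigh at most $1/8+\Phi\le1/4$.

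Call a segment *usable* if it is not lost and neither anchor is in $F$. A usable segment avoids $F$, because every node lies on its own spoke.

### 7.2 An auxiliary graph

The *sites* are the heavy nodes and the centers of touched clusters, excluding nodes of $F$. We define a weighted multigraph $\mathcal M^*$ on the sites. Each usable segment $\sigma$ contributes the following edges, each of weight $f_\sigma/2$.

- **If $C_m$ is untouched,** fix one orientation. Add an edge from the first anchor to the second, *represented* by the piece $P_m$.
- **If $C_m$ is touched,** do the following for both orientations. Let $C_i$ be the first touched cluster of the chain. Add an edge from the first anchor to $z_{C_i}$, represented by $P_{i-1}$. Also add *chain edges* $z_{C_j}z_{C_{j+1}}$ for $i\le j<m$.

The centers used here are sites, since $z_{C_j}$ lies on the spoke of $b_j$, which avoids $F$. In both cases, ignoring directions, the edges of $\sigma$ form a walk between its anchors.

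Each piece represents at most one edge. A representing piece has three properties.

- **(P1)** Its region is disjoint from $F$.
- **(P2)** Its first node is adjacent to the tail of the edge, which is a heavy site.
- **(P3)** If it has no exit, its last node is adjacent to the head of the edge, which is a heavy site. Otherwise its last node equals or is adjacent to its exit, whose spoke avoids $F$ and contains the head.

Obtain $\mathcal M$ from $\mathcal M^*$ as follows. Remove the chain edges. Then, for each touched $C$ and each bridge $(C,b)$ that avoids $F$, add an edge of weight $y'(C,b)$ between the two centers that the bridge joins. Both are sites, by (1).

The chain edges for a pair $(C,C')$ weigh at most $g(C,C')$, which is the total $y'$-weight of its bridges. Among bridges with $C$ touched:

- those whose ramp meets $F$ weigh at most $\Phi$;
- those whose spoke meets $F$ weigh at most $\nu\Phi$, since $y'(C,b)\le u(b)$ and each hierarchy has at most $\nu$ touched clusters.

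By (8), we conclude that
$$\mathcal M\text{ contains }\mathcal M^*\text{ except for edge weight at most }1/8\text{ in total.}\tag{9}$$

### 7.3 Components merge quickly

At the start of a step, partition the sites into *classes*. Two sites are in the same class if they are equal or are connected in the current $W\setminus F$. Let $N\le n$ be the number of classes. For a class $K$, let $\deg K$ be the weight of the edges of $\mathcal M$ with exactly one end in $K$.

**Claim A.** If $s$ and $t$ are in different classes, then $\sum_K\min\{1,\deg K\}\ge\varepsilon N/(64k)$.

*Proof.* Adjacent heavy sites are in the same class. So if two consecutive heavy nodes of a path are sites in different classes, they are the anchors of a segment. If that segment is usable, its walk contributes at least $f_\sigma/2$ to the $\mathcal M^*$-degree of each of the two classes.

First consider the class $K_s$ of $s$. Every remaining path that avoids $F$ has a segment with exactly one anchor in $K_s$. The usable ones among these segments weigh at least $3/4-1/4$. By (9),
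$$\deg K_s\ge\tfrac14-\tfrac18=\tfrac18.$$
This proves the claim when $N\le8k/\varepsilon$.

Now let $K$ be any class containing a heavy node. The remaining paths through that node weigh at least $\varepsilon$. Since $s$ or $t$ is outside $K$, each such path has two consecutive heavy nodes with exactly one in $K$. Choose one such pair for each path. If all chosen pairs were anchors of usable segments, $K$ would have $\mathcal M^*$-degree at least $\varepsilon/2$.

Summed over all such classes, there are three losses.

- Chosen pairs whose other node is in $F$ weigh at most $2k$. Indeed, each node of $F$ has load at most $1$ and belongs to at most two consecutive pairs on a path. The loss in degree is at most $k$.
- A lost segment is chosen by at most two classes. The loss in degree is at most $1/4$.
- Passing from $\mathcal M^*$ to $\mathcal M$ loses at most $1/4$, by (9).

Thus $\deg K\ge\varepsilon/2-\delta_K$, where $\delta_K\ge0$ and $\sum_K\delta_K\le3k/2$.

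The number of classes without a heavy node is at most the number of touched clusters. This is $O(k\Lambda^3)$, and so at most $k/\varepsilon$. Hence
$$\sum_K\min\{1,\deg K\}\ge\frac\varepsilon2\Big(N-\frac k\varepsilon\Big)-\frac{3k}2=\frac{\varepsilon N}2-2k.$$
When $N>8k/\varepsilon$, this is at least $\varepsilon N/4$. ∎

**Claim B.** Given the past, each class $K$ merges with another class during the step with probability $\Omega(\min\{1,\deg K\}/\Lambda^2)$.

*Proof.* For each region $Q$, consider the edges that have exactly one end in $K$ and are represented by pieces of $Q$. At least half of their weight points the same way, either out of $K$ or into $K$. Let $\mathcal A_Q$ be the corresponding pieces.

Suppose the event of Lemma 7(b) occurs for $\mathcal A_Q$, with pieces $P$ and $P'$. By (P1), the path in $U$ avoids $F$. The last node of $P'$ is in $B$, so the spoke of its exit, if it has one, is added to $W$. By (P2) and (P3), $W\setminus F$ now connects the tail of the edge of $P$ to the head of the edge of $P'$. Exactly one of these two sites is in $K$, so $K$ merges.

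Likewise, consider a bridge edge with exactly one end in $K$. Its bridge is added to $W$ with probability equal to its weight, and then $K$ merges.

These events are independent over regions and bridges. Their probabilities sum to $\Omega(\min\{1,\deg K\}/\Lambda^2)$, and the claim follows. ∎

**Proof of Lemma 8.** In a step, the number of classes falls by at least half the number of classes that merge. Let $\Psi=N$ while $s$ and $t$ are in different classes, and $\Psi=0$ afterwards. By Claims A and B,
$$\mathbb E[\Psi_{\text{next}}\mid\text{past}]\le\Big(1-\Omega\Big(\frac{\varepsilon}{k\Lambda^2}\Big)\Big)\Psi .$$
Initially $\Psi\le n$. If $c_1$ is large enough, then $\Pr[\Psi>0]\le1/10$ after $R$ steps. Condition (8) fails with probability at most $1/10$, and the lemma follows. ∎

### 7.4 Proof of Theorem 2(2)

Call a phase *short* if its witness has length at most ten times the bound in (7). Let $W^*$ be the union of the witnesses of all short phases. It does not depend on $F$, and
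$$\ell(W^*)=O(k\Lambda\cdot R\Lambda^5)\,h=O(k^4\Lambda^{15})\,h.$$

Fix $F$. By Lemma 8 and Markov's inequality, with probability at least $1/2$ a phase is short and its witness connects $s$ to $t$ avoiding $F$. The phases are independent, so all of them fail with probability at most $n^{-5k}$.

There are at most $n^{2k}$ sets $F$. Hence, with probability at least $1-n^{-3k}$, the set $W^*$ works for all of them at once. The edges of $G$ whose nodes lie in $W^*$ form the required subgraph of $H$. ∎

## References

- **[ACSZ]** S. Antonakopoulos, C. Chekuri, B. Shepherd, L. Zhang. Buy-at-bulk network design with protection. *Math. Oper. Res.*, 2011.
- **[And]** M. Andrews. Hardness of buy-at-bulk network design. FOCS 2004.
- **[Bar]** Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
- **[CCGGP]** M. Charikar, C. Chekuri, A. Goel, S. Guha, S. Plotkin. Approximating a finite metric by a small number of tree metrics. FOCS 1998.
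- **[CCK]** T. Chakraborty, J. Chuzhoy, S. Khanna. Network design for vertex connectivity. STOC 2008.
- **[CGL]** P. Chalermsook, F. Grandoni, B. Laekhanukit. On survivable set connectivity. SODA 2015.
- **[CHKS]** C. Chekuri, M. Hajiaghayi, G. Kortsarz, M. Salavatipour. Approximation algorithms for nonuniform buy-at-bulk network design. *SIAM J. Comput.*, 2010.
- **[CJ24]** C. Chekuri, R. Jain. Approximation algorithms for hop constrained and buy-at-bulk network design via hop constrained oblivious routing. ESA 2024; arXiv:2404.16725.
- **[CJ26]** C. Chekuri, R. Jain. A polylogarithmic approximation for buy-at-bulk network design with protection. 2026.
- **[CK]** C. Chekuri, N. Korula. Single-sink network design with vertex connectivity requirements. FSTTCS 2008.
- **[CLLZ]** Q. Chen, B. Laekhanukit, C. Liao, Y. Zhang. Survivable network design revisited: group-connectivity. FOCS 2022.
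- **[FZ]** A. Filtser, G. Zuzic. Trees with benefits: stochastic hop-constrained Ramsey-type embeddings with logarithmic expected distortion. arXiv:2612.11460.
- **[GaKR]** N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. SODA 1998.
- **[GH]** I. Gholami, M. Hajiaghayi. Nonuniform buy-at-bulk network design: improved approximation and LP integrality gap. arXiv:2611.06894.
- **[GHZ]** M. Ghaffari, B. Haeupler, G. Zuzic. Hop-constrained oblivious routing. STOC 2021.
- **[GP]** A. Goel, I. Post. An oblivious $O(1)$-approximation for single source buy-at-bulk. FOCS 2009.
- **[GuKR]** A. Gupta, R. Krishnaswamy, R. Ravi. Tree embeddings for two-edge-connected network design. SODA 2010.
- **[HHZ]** B. Haeupler, D. E. Hershkowitz, G. Zuzic. Tree embeddings for hop-constrained network design. STOC 2021.
- **[Räc]** H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
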